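\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\Dir}{\mathsf D}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\q}{\mathbf q}
\newcommand{\m}{\mathbf m}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}

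\begin{document}

\title[Partition functions of Coulomb gases with general potentials]{Partition functions of determinantal Coulomb gases with general smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the log-partition function of the random normal matrix ensemble to all orders in the number $N$ of particles. The potential is only assumed to be smooth and non-critical. No symmetry or analyticity is required, and the droplet may have any number of holes and components. The $O(\log N)$-term is given by the Euler characteristic of the droplet, and the $O(1)$-term contains the spectral determinant of its complement. This proves the Jancovici--Manificat--Pisani and Zabrodin--Wiegmann predictions at $\beta=2$. For disconnected droplets, a Riemann theta function appears in addition. We also treat planar symplectic ensembles whose droplet is a pair of conjugate components off the real axis.
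\end{abstract}

\maketitle

\section{Introduction and main results}

Let $Q:\C\to\R\cup\{+\infty\}$ be an external potential, and write $dA=d^2z/\pi$ and $\Delta=\partial\db$. The determinantal and Pfaffian Coulomb gases, also called the random normal matrix and planar symplectic ensembles, have the partition functions
\begin{align*}
\ZZ_N&:=\frac1{N!}\int_{\C^N}\prod_{j>k}|z_j-z_k|^2\prod_{j=1}^Ne^{-NQ(z_j)}\,dA(z_j),\\
\wt\ZZ_N&:=\frac1{N!}\int_{\C^N}\prod_{j>k}|z_j-z_k|^2|z_j-\bar z_k|^2\prod_{j=1}^N|z_j-\bar z_j|^2e^{-2NQ(z_j)}\,dA(z_j).
\end{align*}
The particles accumulate on the \emph{droplet} $S$. This is the support of the probability measure $\mu_Q$ that minimizes
\[
I_Q[\mu]:=I_0(\mu,\mu)+\int Q\,d\mu,\qquad I_0(\mu,\nu):=\iint\log\frac1{|z-w|}\,d\mu(z)\,d\nu(w).
\]
Our subject is the way in which the geometry of $S$ enters these partition functions as $N\to\infty$.

\subsection{Summary of previous results}

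\begin{itemize}
\item \textbf{(Predictions)} Jancovici, Manificat and Pisani \cite{JMP} predicted a term $-\frac{\chi}{12}\log N$ in $\log\ZZ_N$, where $\chi$ is the Euler characteristic of $S$. Zabrodin and Wiegmann \cite{ZW} predicted the $O(1)$-term. See \cite{BYY} for a recent account of these conjectures.
\smallskip
\item \textbf{(General potentials)} Lebl\'e and Serfaty \cite{LS} obtained the expansion through the $O(N)$-term, at every temperature. Rougerie \cite{Ro} studied how the free energy varies with the holes of the droplet.
\smallskip
\item \textbf{(Radially symmetric potentials)} Byun, Kang and Seo \cite{BKS} reached the $O(1)$-terms of $\log\ZZ_N$ and $\log\wt\ZZ_N$. Their error is $O(N^{-1})$ for an annulus and $O(N^{-1/12}(\log N)^3)$ for a disc. Ameur, Charlier and Cronvall \cite{ACC} treated several concentric components and found oscillatory terms. Hard walls and other singularities are covered in \cite{No}.
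\smallskip
\item \textbf{(Special non-radial potentials)} The conjectures were verified for the Ginibre potential with a point charge by Byun, Seo and Yang \cite{BSY}. Byun, Yang and Yoo \cite{BYY} verified them for the elliptic Ginibre potential with a point charge, when the droplet is connected. Lemniscate ensembles are studied in \cite{By}.
\smallskip
\item \textbf{(Linear statistics)} For analytic potentials with a simply connected droplet, Bourgade, Le Doussal and Schehr \cite{BLS} expand the means of linear statistics to high order, using the orthogonal polynomial asymptotics of Hedenmalm and Wennman \cite{HW}. A preprint of Hedenmalm and Wennman on a global expansion of the polynomial Bergman density is cited in \cite{No}. We have not been able to consult it, and it may overlap with Theorem~\ref{Thm_connected}. Non-radial fluctuations across a spectral gap are studied in \cite{AC}.
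\end{itemize}

\subsection{Main results}

Our results are the following.
\begin{enumerate}[label=(\roman*)]
\item For a connected droplet with any number of holes, we prove the conjectured expansion of $\log\ZZ_N$ and continue it to all orders.
\item For a disconnected droplet, we show that the same formula holds with an additional theta function, again to all orders.
\item We expand $\log\wt\ZZ_N$ for a general class of droplets that avoid the real axis.
\end{enumerate}

Throughout, $Q$ is lower semicontinuous and $\liminf_{z\to\infty}Q(z)/(2\log|z|)>1$. Put $L_\mu(z):=\int\log|z-w|^2\,d\mu(w)$. By Frostman's theorem \cite{ST} there is a constant $\gamma$ such that $V:=L_{\mu_Q}+\gamma$ satisfies $Q\ge V$ in $\C$ and $Q=V$ on $S$, up to polar sets. We call $Q$ \emph{regular} if
\begin{enumerate}[label=(A\arabic*)]
\item $S$ is the closure of an open set bounded by finitely many disjoint $C^\infty$ Jordan curves;
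\item $Q$ is $C^\infty$ and $\Delta Q>0$ in a neighborhood of $S$;
\item $Q>V$ outside $S$.
\end{enumerate}
In this case $d\mu_Q=\Delta Q\cdot\mathbf 1_S\,dA$. The potentials of \cite{BKS} are regular. We write
\[
\rho:=\Delta Q,\qquad\varphi:=\tfrac12\log\rho,\qquad E_Q[\mu_Q]:=\int\log\rho\,d\mu_Q .
\]
For a function $f$ on $S$, let $f^S$ be its bounded harmonic extension to $\C\setminus S$, and set
\[
\Dir_S(f,g):=\frac14\int_\C\nabla f^S\cdot\nabla g^S\,dA,\qquad\Dir_S(f):=\Dir_S(f,f).
\]
Equip $\hat\C$ with a smooth rotation invariant conformal metric that is Euclidean on a large disc containing $S\cup\overline\D$. Let $\Det U$ be the zeta-regularized determinant of the Dirichlet Laplace--Beltrami operator on $U$, and put
\begin{equation}\label{G def}
\GG(S):=-\frac12\log\frac{\Det(\hat\C\setminus S)}{\Det(\hat\C\setminus\overline\D)}-\frac{\chi-1}2\log\Det\D .
\end{equation}
This number does not depend on the metric. Lemmas~\ref{Lem_PA} and \ref{Lem_gluing} express it through conformal maps. With $\kappa$ the signed curvature of $\partial S$, so that $\oint\kappa\,ds=2\pi\chi$, we define
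\begin{equation}\label{F def}
F_Q[S]:=\GG(S)+\frac12\Dir_S(\varphi)-\frac1{24}\int_S|\nabla\varphi|^2\,dA-\frac1{12\pi}\oint_{\partial S}\kappa\varphi\,ds-\frac14\int_S\Delta\varphi\,dA .
\end{equation}

\begin{thm}[\textbf{Connected droplet case}]\label{Thm_connected}
Let $Q$ be regular and let $S$ be connected. There are constants $c_k$ such that, for every $M\ge1$,
\begin{equation}\label{main}
\begin{split}
\log\ZZ_N&=-N^2I_Q[\mu_Q]-\frac12N\log N+\Big(\frac{\log(2\pi)}2-\frac12E_Q[\mu_Q]\Big)N\\
&\quad-\frac\chi{12}\log N+\chi\,\zeta'(-1)+F_Q[S]+\sum_{k=1}^{M-1}\frac{c_k}{N^k}+O(N^{-M}).
\end{split}
\end{equation}
\end{thm}

Now let $S$ have components $S_1,\dots,S_m$, which may be nested. For $1\le i,j\le m-1$, put
\[
\tau_i:=\mu_Q(S_i),\qquad\Sigma_{ij}:=\Dir_S(\mathbf 1_{S_i},\mathbf 1_{S_j}),\qquad\alpha_i:=-\Dir_S(\mathbf 1_{S_i},\varphi).
\]
The matrix $\Sigma$ is positive definite, and the theta function
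\[
\Theta(u):=\sum_{k\in\Z^{m-1}}e^{-2\pi^2k\cdot\Sigma k+2\pi i\,k\cdot u}
\]
is positive on $\R^{m-1}$ by Poisson summation.

\begin{thm}[\textbf{Disconnected droplet case}]\label{Thm_multi}
Let $Q$ be regular, and let $\boldsymbol\tau=(\tau_1,\dots,\tau_{m-1})$. There are continuous functions $c_k$ on $\R^{m-1}/\Z^{m-1}$ such that, for every $M\ge1$,
\begin{equation*}
\begin{split}
\log\ZZ_N&=-N^2I_Q[\mu_Q]-\frac12N\log N+\Big(\frac{\log(2\pi)}2-\frac12E_Q[\mu_Q]\Big)N-\frac\chi{12}\log N\\
&\quad+\chi\,\zeta'(-1)+F_Q[S]+\log\Theta(N\boldsymbol\tau+\alpha)+\sum_{k=1}^{M-1}\frac{c_k(N\boldsymbol\tau)}{N^k}+O(N^{-M}).
\end{split}
\end{equation*}
\end{thm}

\begin{thm}[\textbf{Planar symplectic ensemble off the real axis}]\label{Thm_symplectic}
Let $Q$ be regular with $Q(\bar z)=Q(z)$. Suppose that $S\cap\R=\emptyset$ and that $S^+:=S\cap\{\im z>0\}$ is connected. Put $f(z):=\log|z-\bar z|$. There are constants $\wt c_k$ such that, for every $M\ge1$,
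\begin{equation*}
\begin{split}
\log\wt\ZZ_N&=-2N^2I_Q[\mu_Q]-\frac12N\log N+\Big(\frac{\log(4\pi)}2+\int f\,d\mu_Q-\frac12E_Q[\mu_Q]\Big)N\\
&\quad-\frac\chi{24}\log(2N)+\frac\chi2\zeta'(-1)+\wt F+\sum_{k=1}^{M-1}\frac{\wt c_k}{N^k}+O(N^{-M}),
\end{split}
\end{equation*}
where
\[
\wt F:=F_Q[S^+]-\frac12\Dir_{S^+}(\varphi)+\frac14\Dir_S(f-\varphi)+\frac12\int_{S^+}\Delta f\,dA-\frac12\log\det(1-T_0).
\]
Here $T_0$ is the trace class operator that represents the form $\iint\log|z-\bar w|\,dX(z)\,dX(w)$ with respect to the inner product $I_0$, on the space of charges $X$ on $S^+$ with finite energy and zero total mass.
\end{thm}

\begin{rem}[\textbf{Comparison with earlier results}]
Theorem~\ref{Thm_connected} contains part (i) of both main theorems of \cite{BKS}. In the disc case it gives the error $O(N^{-1})$ that was expected there. It also contains the expansions of \cite{BSY,BYY} for non-critical connected droplets, while Theorem~\ref{Thm_multi} covers the non-critical two-component regime of the model in \cite{BYY}.
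\end{rem}

\begin{rem}[\textbf{Scope}]
When one of (A1)--(A3) fails, other terms are known to appear; see \cite{BSY}, \cite{AL,By} and \cite{ACC}, respectively. We prove nothing at other temperatures. We also do not treat symplectic ensembles whose droplet meets the real axis. In particular, Theorem~\ref{Thm_symplectic} does not contain part (ii) of the theorems of \cite{BKS}.
\end{rem}

\subsection{Outline of the proof}
In the radial case one sums the logarithms of all $N$ orthogonal norms. This is not available in general, because the droplets of smaller mass may be singular. Instead, we show that the error in \eqref{main} is essentially unchanged by two local operations.
\begin{itemize}
\item \textbf{Growth.} We add particles one at a time, so that one boundary curve moves outward. Each step multiplies the partition function by a single orthogonal norm.
\item \textbf{Variation in the bulk.} We change $Q$ inside the droplet. This is controlled by the bulk expansion of the one-point function.
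\end{itemize}
Any small perturbation of $Q$ is obtained by growing the droplet past its boundary, changing $Q$ in what is now the bulk, and undoing the growth. The regular potentials of a given topology form a connected set, so it remains to compute one example for each number of holes. For a disconnected droplet, we write the interaction between the components as a Gaussian average and apply a uniform version of Theorem~\ref{Thm_connected} to each component.

Several ingredients have known antecedents. Lemma~\ref{Lem_norm} is a version for smooth potentials of results of Hedenmalm and Wennman \cite{HW,HW2}, and its proof uses the $\db$-ansatz of \cite{He}. Lemma~\ref{Lem_bulk} is the Tian--Catlin--Zelditch expansion; see \cite{BBS,Lu}. Stability of regular droplets goes back to \cite{Sc}. We prove these three facts in the uniform form that we need. Deformation to a solvable model is the strategy of \cite{BSY,BYY}. The Gaussian decoupling follows Shcherbina's treatment \cite{Sh} of multi-cut ensembles on the line, for which the complete expansion is due to Borot and Guionnet \cite{BG}.

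\subsection*{Plan of the paper}
Section~\ref{Sec_connected} proves Theorem~\ref{Thm_connected}. Section~\ref{Sec_multi} deduces Theorems~\ref{Thm_multi} and \ref{Thm_symplectic}. Section~\ref{Sec_examples} evaluates the formulas in examples.

\section{Proof of Theorem~\ref{Thm_connected}}\label{Sec_connected}

\subsection{Regular pairs}
Let $K\subset\C$ be a smoothly bounded compact set, and let $\PP_n$ be the space of polynomials of degree less than $n$. Put
\[
\ZZ_n(W;K):=\frac1{n!}\int_{K^n}\prod_{j>k}|z_j-z_k|^2\prod_je^{-W(z_j)}\,dA(z_j).
\]
This is the Gram determinant of $1,\dots,z^{n-1}$ in $L^2(K,e^{-W}dA)$.

For a pair $\q=(Q,\tau)\in C^\infty(K)\times(0,\infty)$, let $\mu$ minimize $I_Q$ among positive measures of mass $\tau$ on $K$. Define $I=I_Q[\mu]$, $S$, $\gamma$, $V=L_\mu+\gamma$ and $F=F_Q[S]$ as before. We call $\q$ \emph{regular} if the following hold:
\begin{itemize}
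\item $\Delta Q>0$ on $K$, and $Q>V$ on $K\setminus S$;
\item $S$ is connected, satisfies (A1), and lies in the interior of $K$;
\item no component of $\C\setminus S$ is contained in $K$.
\end{itemize}
Let $\Omega_0\ni\infty$ and $\Omega_1,\dots,\Omega_d$ be the components of $\hat\C\setminus S$, so that $\chi=1-d$. Fix $a_0=\infty$ and points $a_\ell\in\Omega_\ell\setminus K$. Let $\psi_\ell:\D\to\Omega_\ell$ be conformal with $\psi_\ell(0)=a_\ell$.

A function of $\q$ is called \emph{smooth} if, for each $k$, it is locally the restriction of a $C^k$ map on an open subset of $C^s(K)\times\R$, for some $s$. For functions with values in $C^\infty(\overline\D)$, we require this with values in $C^k(\overline\D)$. The notation $A_N\sim\sum_kb_kN^{-k}$ means an asymptotic expansion to all orders that has smooth coefficients and is uniform on compact sets of regular pairs.

Define
\[
\FF_N(\q):=-N^2I+\frac{N\tau}2\log\frac{2\pi}N-N\int\varphi\,d\mu+\chi\Big(\zeta'(-1)-\frac{\log N}{12}\Big)+F,
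\]
and, when $n:=N\tau$ is an integer,
\[
\EE_N(\q):=\log\ZZ_n(NQ;K)-\FF_N(\q).
\]
We shall prove the following uniform statement.

\begin{prop}\label{Prop_uniform}
For regular pairs, $\EE_N(\q)\sim\sum_{k\ge1}c_k(\q)N^{-k}$.
\end{prop}

Norms and inner products in this section are those of $L^2(K,e^{-NQ}dA)$. We use two standard estimates. The first is the sub-mean value inequality for holomorphic $p$,
\begin{equation}\label{submean}
|p(z)|^2e^{-NQ(z)}\le CN\int_{|z'-z|<N^{-1/2}}|p|^2e^{-NQ}\,dA .
\end{equation}
Let $K'\subset K$ be a neighborhood of $S$. By \eqref{submean} on $S$ and the maximum principle, every $p\in\PP_n$ satisfies $|p|^2\le CNe^{NV}\int_{K'}|p|^2e^{-NQ}dA$ in $\C$. Hence
\begin{equation}\label{localization}
\int_{K\setminus K'}|p|^2e^{-NQ}\,dA\le Ce^{-cN}\int_{K'}|p|^2e^{-NQ}\,dA .
\end{equation}
Applying this in each variable shows that replacing $K$ by $K'$ changes $\log\ZZ_n$ by $O(e^{-cN})$. The same argument applies with $K=\C$ to any regular potential, whether or not $S$ is connected. Thus Proposition~\ref{Prop_uniform} implies Theorem~\ref{Thm_connected}.

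The second estimate is H\"ormander's \cite[Theorem 4.4.2]{Ho}. For subharmonic $W$, the equation $\db u=f$ has a solution with $\int|u|^2e^{-W}(1+|z|^2)^{-2}dA\le\int|f|^2e^{-W}dA$. Take $W=(1-1/n)NV$. For smooth $f$ supported in $S$, we obtain
\begin{equation}\label{Hormander}
\db u=f,\qquad u=O(|z|^{n-1})\ \text{ at }\infty,\qquad\|u\|\le C\|f\| .
\end{equation}

\begin{lem}\label{Lem_stability}
The regular pairs form an open set. Suitably normalized, the maps $\psi_\ell$ depend smoothly on $\q$.
\end{lem}

\begin{proof}
For a regular pair, $\partial Q=\partial L_\mu$ on $\partial S$. Consequently,
\begin{equation}\label{extension}
\begin{gathered}
\partial Q|_{\partial\Omega_\ell}\text{ extends holomorphically to }\Omega_\ell\text{ for each }\ell,\\
\text{and for $\ell=0$ the extension is }\tau/z+O(z^{-2}).
\end{gathered}
\end{equation}
Conversely, suppose that a connected, smoothly bounded $S$ satisfies \eqref{extension}. By the Stokes and Cauchy--Pompeiu formulas, $\mu=\rho\mathbf 1_SdA$ has mass $\tau$ and $Q-L_\mu$ is constant on $S$. Outside $S$ we then have
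\begin{equation}\label{quadratic}
Q-V=2\rho\operatorname{dist}(\cdot,S)^2+O(\operatorname{dist}(\cdot,S)^3).
\end{equation}
So the inequality $Q>V$ survives small perturbations, and it suffices to solve \eqref{extension} for nearby pairs, one curve at a time. For $\ell=0$, replace $Q$ by $Q-\tau\log|z-b|^2$ with $b$ interior to $S$, and use the coordinate $1/(z-b)$. This reduces the problem to a bounded component.

Let $\Pi_-$ be the projection onto negative Fourier modes on $\T$. We seek a holomorphic $\psi$ with boundary values in $H^s(\T)$, $s\ge3$, with $\psi(0)=a_\ell$ and $\psi'(0)>0$, together with a real number $\beta$, such that
\begin{equation}\label{IFT}
\Pi_-(\partial Q\circ\psi)=i\beta\bar w .
\end{equation}
Since $\re\oint\partial Q\,dz=0$ on closed curves, every solution has $\beta=0$.

At a solution, let $\mathcal C$ be the holomorphic extension of $\partial Q$. Differentiating $\partial Q=\mathcal C$ along the curve gives
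\begin{equation}\label{tangent}
(\partial^2Q-\mathcal C')\,w\psi'=\rho\,\overline{w\psi'}\qquad\text{on }\T .
\end{equation}
Write a variation of $\psi$ as $\dot\psi=w\psi'u$, where $u$ is holomorphic and $u(0)$ is real. Since $\Pi_-(\mathcal C'\dot\psi)=0$, the linearization of \eqref{IFT} is
\[
(u,\dot\beta)\longmapsto\Pi_-\Big(\frac{2\rho|\psi'|^2\re u-i\dot\beta\psi'(0)}{w\psi'}\Big).
\]
The function $2\rho|\psi'|^2\re u$ is an arbitrary real element of $H^s$. Hence the modes $\le0$ of the numerator are arbitrary, and they determine $(u,\dot\beta)$. Division by $w\psi'$ followed by $\Pi_-$ maps these modes isomorphically onto $\Pi_-H^s$. The implicit function theorem therefore applies in $H^s$ at every smooth solution.

It remains to see that nearby $H^3$ solutions are smooth. If $\psi\in H^s$, then \eqref{tangent} gives
\[
\overline{w\psi'}=\Pi_-\big(\rho^{-1}\partial^2Q\cdot w\psi'-\rho^{-1}\cdot w(\mathcal C\circ\psi)'\big).
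\]
For holomorphic $g$ we have $\|\Pi_-(fg)\|_{H^s}\le\|f\|_{H^s}\|\hat g\|_{\ell^1}$. Thus $\psi\in H^{s+1}$, and we conclude by induction.
\end{proof}

Put $\varepsilon_0=-1$ and $\Lambda_0=\log|w^2\psi_0'|$. For $\ell\ge1$, put $\varepsilon_\ell=1$ and $\Lambda_\ell=\log|\psi_\ell'|$. Each $\Lambda_\ell$ is harmonic in $\D$. We write $[f]$ for the mean of $f$ over $\T$.

\begin{lem}\label{Lem_PA}
For connected $S$,
\[
\GG(S)=\sum_{\ell=0}^d\Big(\frac1{24}\int_\D|\nabla\Lambda_\ell|^2\,dA+\frac{\varepsilon_\ell}6\Lambda_\ell(0)\Big).
\]
\end{lem}

\begin{proof}
By the Polyakov--Alvarez formula \cite{OPS}, replacing $|dw|^2$ by $e^{2s}|dw|^2$ on $\D$ increases $-\frac12\log\Det$ by
\[
\frac1{24}\int_\D|\nabla s|^2\,dA+\frac16[s]+\frac14[\partial_ns].
\]
For a hole, take $s=\Lambda_\ell$. For $\Omega_0$, write the metric on $\hat\C$ as $e^{2\omega}|dz|^2$. Then $s=\Lambda_0+b$, where $b=\omega\circ\psi_0-2\log|w|$ vanishes on $\T$. So $b$ is Dirichlet-orthogonal to $\Lambda_0$, and $[\partial_ns]=-2$.

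Moreover, $\pi\int|\nabla b|^2dA$ is the integral of $b$ against the curvature measure. That measure is rotation invariant and has mass $4\pi$. The mean of $\log|\psi_0^{-1}|$ over a large circle $|z|=r$ is $\Lambda_0(0)-\log r$. Hence $\int|\nabla b|^2dA=C-8\Lambda_0(0)$, with $C$ independent of $S$. Subtracting the case $S=\overline\D$ gives the formula.
\end{proof}

\subsection{Asymptotics of the orthogonal norm}
Fix a component $\Omega=\Omega_\ell$, drop the index $\ell$, and put $\Gamma=\partial\Omega$. Let $w=w(z)$ be the inverse of $\psi$. We use the coordinates $w=e^{i\theta-y}$, so that $\Omega=\{y>0\}$. Set
\[
\lambda:=\log|w\psi'(w)|=\Lambda-\varepsilon y,\qquad\sigma:=\varphi+\lambda,
\]
and, on $\Gamma$,
\[
v:=\tfrac12e^{-2\sigma},\qquad J:=\partial_y(\varphi^S-\varphi)\big|_{y=0+}.
\]
Integration by parts gives
\begin{equation}\label{parts}
[v\sigma_{\theta\theta}]=2[v\sigma_\theta^2].
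\end{equation}
Let $e_a=1/(z-a)$ if $a\ne\infty$, and $e_\infty=z^n$. We use the convention $V(\infty):=\gamma$.

\begin{lem}\label{Lem_norm}
The norm $h_N:=\min_{p\in\PP_n}\|e_a+p\|^2$ satisfies
\[
\log h_N+NV(a)+\varepsilon\Lambda(0)-\frac12\log\frac{2\pi}N+[\varphi]\sim\sum_{k\ge1}\mathfrak B_kN^{-k},
\]
where
\[
\mathfrak B_1=\Big[v\Big(\frac14(1+J)^2-\frac1{12}\sigma_y^2-\frac18\sigma_{yy}\Big)\Big].
\]
\end{lem}

\begin{proof}
Write $V=2\re g$ in $\Omega$, with $g$ holomorphic. If $a=\infty$, then $g$ is multivalued, but $e^{Ng}$ is single-valued. Extend $g$, $w$ and the other holomorphic functions below smoothly to a thin collar of $\Gamma$, by a fixed extension operator. Their $\db$-derivatives are \emph{flat}: they vanish in $\Omega$ and are $O(|y|^k)$ for every $k$. By \eqref{quadratic},
\[
R:=Q-2\re g=r^2
\]
in the collar, where $r$ is smooth, positive in $\Omega$, and $dr\ne0$. A flat function multiplied by $e^{-NR/2}$ is $O(N^{-k})$ for every $k$.

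\emph{Step 1: a recursion.} We construct
\[
B_k=\hat B_k(w)\,\frac{\sqrt{w'}}w,\qquad H_k=\hat H_k(w)\sqrt{w'},
\]
with $\hat B_k,\hat H_k$ holomorphic in $\D$ and smooth up to $\T$, and smooth functions $G_k$ in the collar, such that
\begin{equation}\label{recursion}
\bar B_k=(H_k-2rG_k)\,\db r+\db G_{k-1},\qquad G_{-1}=0 .
\end{equation}
If \eqref{recursion} holds on $\Gamma$, then $G_k$ is obtained by dividing by $2r\db r$.

Let $D$ be holomorphic in $\D$ with $|D|^2=e^{\varphi^S}$ and $D(0)>0$. By \eqref{quadratic}, $\db r=-e^\varphi\,\overline{w'}/(\sqrt2\,|w'|\bar w)$ on $\Gamma$. So on $\Gamma$, equation \eqref{recursion} reads
\[
\overline{\hat B_k/D}+\frac1{\sqrt2}D\hat H_k=\overline{w/(D\sqrt{w'})}\;\db G_{k-1}.
\]
Take $\hat B_0=D$ and $\hat H_0=-\sqrt2/D$. For $k\ge1$, splitting the right-hand side into negative and non-negative modes gives a unique solution with $\hat B_k(0)=0$. Put $B=\sum_{k\le M}N^{-k}B_k$, and define $\hat B$, $H$ and $G$ likewise.

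\emph{Step 2: approximate orthogonality.} Let $\Phi(r)=\int_{-\infty}^re^{-Nt^2}dt$. By \eqref{recursion},
\[
\bar Be^{-NR}=\db\big(H\Phi(r)+N^{-1}Ge^{-NR}\big)-\Phi(r)\,\db H-N^{-M-1}e^{-NR}\,\db G_M .
\]
Let $\vartheta$ be a cutoff supported in the collar and equal to $1$ near $\Gamma$, and put $u=\vartheta Be^{Ng}$. For $p\in\PP_n$,
\[
\langle p,u\rangle=\int\vartheta\,pe^{-Ng}\,\bar Be^{-NR}\,dA .
\]
Insert the preceding identity and integrate by parts. We have
\[
\Phi(r)=\sqrt{\pi/N}\,\mathbf 1_\Omega+O(e^{-NR}),\qquad|pe^{-Ng}|e^{-NR/2}=|p|e^{-NQ/2},
\]
and $\db g$, $\db H$ are flat. The Cauchy--Schwarz inequality therefore gives
\[
\langle p,u\rangle=-\sqrt{\pi/N}\int_\Omega\db\vartheta\cdot pe^{-Ng}H\,dA+O(N^{-M}\|p\|).
\]
The function $pe^{-Ng}H$ is holomorphic in $\Omega$, and it is $O(z^{-2})$ if $a=\infty$. So the integral vanishes by Cauchy's theorem.

\emph{Step 3: correction.} Let $u^+$ equal $Be^{Ng}$ in $\Omega$ and $u$ elsewhere. Then $\|u^+-u\|=O(e^{-cN})$. Away from $a$, the function $\db u^+$ is supported in $S$ and has norm $O(N^{-M})$. By \eqref{Hormander}, there is $p^*\in\beta e_a+\PP_n$ with $\|p^*-u\|=O(N^{-M})$, where $\beta$ is the leading coefficient of $Be^{Ng}$ at $a$. In both cases $a\ne\infty$ and $a=\infty$,
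\[
|\beta|^2=\exp\big(NV(a)+\varepsilon\Lambda(0)+[\varphi]\big).
\]
Together with Step 2, this gives $|\beta|^2h_N=\|u\|^2+O(N^{-M})$.

\emph{Step 4: Laplace's method.} Up to flat errors,
\[
\|u\|^2=\frac1\pi\iint\vartheta^2\,|\hat B/D|^2e^{A-NR}\,dy\,d\theta,
\]
where $A:=\varphi^S+\lambda+y$ is continued smoothly from $y>0$. Laplace's method in $y$ expands $\sqrt{N/2\pi}\,\|u\|^2$ in powers of $1/N$, with leading term $1$. The contribution of $\hat B_1$ to the next coefficient is $2\re[\hat B_1/D]=0$. Let $A_j$ and $R_j$ denote $y$-derivatives at $y=0$. Then
\[
\mathfrak B_1=\Big[\frac{A_2+A_1^2}{2R_2}-\frac{A_1R_3}{2R_2^2}-\frac{R_4}{8R_2^2}+\frac{5R_3^2}{24R_2^3}\Big].
\]
Since $A$ is harmonic and equals $\sigma$ on $\Gamma$, we have $A_1=\sigma_y+1+J$ and $A_2=-\sigma_{\theta\theta}$. Since $R_{yy}+R_{\theta\theta}=4e^{2\sigma}$ for $y\ge0$, and $R=R_y=0$ on $\Gamma$, we have
\[
R_2=2/v,\qquad R_3=2\sigma_yR_2,\qquad R_4=(2\sigma_{yy}+4\sigma_y^2-2\sigma_{\theta\theta}-4\sigma_\theta^2)R_2 .
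\]
Substituting these and using \eqref{parts} gives the stated $\mathfrak B_1$. Each coefficient, and each error constant, involves only finitely many derivatives of $Q$ and $\psi$. Smoothness and uniformity therefore follow from Lemma~\ref{Lem_stability}.
\end{proof}

\subsection{Growth of the droplet}
The growth into $\Omega$ is the family
\[
\q^t:=\begin{cases}(Q+t\log|z-a|^2,\ \tau+t)&\text{if }a\ne\infty,\\(Q,\ \tau+t)&\text{if }a=\infty.\end{cases}
\]
It leaves $\varphi$ unchanged. By \eqref{extension}, it moves only the curve $\Gamma$. Dots denote derivatives in $t$.

\begin{lem}\label{Lem_variation}
The curve $\Gamma$ moves with velocity $v>0$ in the $y$-direction. With $P:=\int\varphi\,d\mu$, we have
\[
\dot I=V(a),\quad\ddot I=2\varepsilon\Lambda(0),\quad\dddot I=-2[v],\quad\dot P=[\varphi],\quad\ddot P=-[vJ],
\]
and
\[
\dot F=\mathfrak B_1-\tfrac13[v]-\tfrac12[vJ].
\]
\end{lem}

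\begin{proof}
The function $R=Q-V$ vanishes together with its gradient on the moving curve. Hence $\dot R$ vanishes on $\Gamma$. It is harmonic in $\Omega\setminus\{a\}$ and equals $\log|w|^2+O(1)$ at $a$, so $\dot R=-2y$. Differentiating $R_y=0$ shows that the velocity is $2/R_2=v$. Thus $\dot\mu=d\theta/2\pi$ and $\dot P=[\varphi]$.

Next, $\dot I=\gamma+\int\dot Q\,d\mu=V(a)$. From $\dot V=\dot Q+2y$ we get $\ddot I=2\varepsilon\Lambda(0)$. Differentiating the boundary condition $\varphi^S=\varphi$ gives $\dot\varphi^S=-vJ$ on $\Gamma$. Since $[\varphi]=\varphi^S(a)$, this yields $\ddot P=-[vJ]$.

The function $\dot\psi/(iw\psi')$ is holomorphic in $\D$, and its imaginary part on $\T$ is $v$. Write it as $u+iv$. Then
\[
\dot\Lambda=v_y+u\lambda_\theta+v\lambda_y .
\]
Letting $y\to\infty$ gives $\varepsilon\dot\Lambda(0)=-[v]$, and hence $\dddot I=-2[v]$.

We now differentiate the terms of \eqref{F def}, taking gradients in $(\theta,y)$. First,
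\[
\frac d{dt}\int_\D|\nabla\Lambda|^2\,dA=-4[\dot\Lambda\Lambda_y].
\]
We have $[v_y\Lambda_y]=-[v\lambda_{\theta\theta}]$. The holomorphic function $(u+iv)(\Lambda_\theta-i\Lambda_y)^2$ vanishes at $w=0$, so $2[u\lambda_\theta\Lambda_y]=[v(\lambda_\theta^2-\Lambda_y^2)]$. Using $\Lambda_y=\lambda_y+\varepsilon$ and Lemma~\ref{Lem_PA}, we obtain
\[
\dot\GG=-\tfrac1{12}\big[v(|\nabla\lambda|^2-2\lambda_{\theta\theta}+1)\big].
\]
Second,
\[
\tfrac d{dt}\tfrac12\Dir_S(\varphi)=\tfrac14\big[v(\varphi_y^2-(\varphi^S_y)^2)-2\dot\varphi^S\varphi^S_y\big]=\tfrac14[vJ^2].
\]
Third, on the curve $y=tv(\theta)$ we have $\kappa\,ds=(\lambda_y-tv_\theta\lambda_\theta-tv_{\theta\theta}+O(t^2))\,d\theta$. Since $\lambda_{yy}=-\lambda_{\theta\theta}$, integration by parts gives
\[
\frac d{dt}\frac1{12\pi}\oint\kappa\varphi\,ds=\tfrac16\big[v(\nabla\varphi\cdot\nabla\lambda-\varphi_{\theta\theta})\big].
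\]
The two area integrals in \eqref{F def} contribute $-\frac1{12}[v|\nabla\varphi|^2]$ and $-\frac18[v(\sigma_{yy}+\sigma_{\theta\theta})]$. In total,
\[
\dot F=\big[v\big(\tfrac14J^2-\tfrac1{12}(|\nabla\sigma|^2-2\sigma_{\theta\theta}+1)-\tfrac18(\sigma_{yy}+\sigma_{\theta\theta})\big)\big].
\]
The tangential derivatives cancel by \eqref{parts}. What remains is $\mathfrak B_1-\frac13[v]-\frac12[vJ]$.
\end{proof}

\begin{lem}\label{Lem_growth}
Suppose that $\q^s$ is regular for $0\le s\le t$, and that $N\tau$ and $Nt$ are integers. Then
\[
\EE_N(\q^t)-\EE_N(\q)\sim\sum_{k\ge1}b_k(\q,t)N^{-k},
\]
uniformly in $t$ as well.
\end{lem}

\begin{proof}
The partition function of $\q^{1/N}$ is the Gram determinant of $1,\dots,z^{n-1},e_a$ for the weight $e^{-NQ}$. For $a\ne\infty$, this follows from a unimodular change of the basis $z^j/(z-a)$, $0\le j\le n$. Hence it equals $h_N\ZZ_n(NQ;K)$. On the other hand, Taylor's formula and Lemma~\ref{Lem_variation} give
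\[
\FF_N(\q^{1/N})-\FF_N(\q)=-NV(a)-\varepsilon\Lambda(0)+\frac12\log\frac{2\pi}N-[\varphi]+\frac{\mathfrak B_1}N+\cdots .
\]
By Lemma~\ref{Lem_norm}, $\EE_N(\q^{1/N})-\EE_N(\q)$ has an expansion that starts at order $N^{-2}$. Sum this over the $Nt$ steps with the Euler--Maclaurin formula.
\end{proof}

\subsection{Variation in the bulk}
Let $\mathbf R_N(z):=\sup_{p\in\PP_n}|p(z)|^2e^{-NQ(z)}/\|p\|^2$ be the one-point function.

\begin{lem}\label{Lem_bulk}
Locally uniformly in the interior of $S$,
\[
\mathbf R_N\sim N\rho+\Delta\varphi+\frac1{3N}\Delta\Big(\frac{\Delta\varphi}\rho\Big)+\cdots .
\]
All coefficients are polynomials in $1/\rho$ and the derivatives of $\rho$.
\end{lem}

\begin{proof}
Place the point at $0$. In formal power series in $z,\bar z$, write $Q=2\re g+R$, with $g$ holomorphic and $R$ divisible by $z\bar z$. Put $b=\db R/z$, so that $\partial(zb)=\rho$. The conditions
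\[
bG_k=\bar B_k+z^{-1}\db G_{k-1},\qquad G_k|_{z=0}=\delta_{k0},\qquad G_{-1}=0
\]
determine series $G_k(z,\bar z)$ and $B_k(z)$ recursively. One finds
\begin{gather*}
G_0=1-z\,\partial\varphi+\tfrac13z^2\big((\partial\varphi)^2-\partial^2\varphi\big)+O(z^3),\qquad G_1=-\tfrac13z\,\partial(\Delta\varphi/\rho)+O(z^2),\\
\bar B_0=\rho,\qquad\bar B_1=\Delta\varphi,\qquad\bar B_2=\tfrac13\Delta(\Delta\varphi/\rho),
\end{gather*}
where the coefficients are evaluated at $(0,\bar z)$.

Let $G=\sum N^{-k}G_k$ and $B=\sum N^{-k}B_k$. Truncate these series and $g$ at a sufficiently high order, and redefine $R:=Q-2\re g$. Near $0$ we then have $R\ge c|z|^2$ and
\[
\db(Ge^{-NR}/z)=\delta_0-N\bar Be^{-NR}+O(N^{-M}+N|z|^{2M+2})\,e^{-NR}.
\]
With a cutoff $\vartheta$ near $0$, the function $u=N\vartheta Be^{Ng}$ therefore satisfies
\[
\langle p,u\rangle=p(0)e^{-Ng(0)}+O(N^{-M}\|p\|),\qquad p\in\PP_n .
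\]
By \eqref{Hormander}, $u$ is exponentially close to $\PP_n$. Hence it is $O(N^{-M})$-close to the element $p_0\in\PP_n$ that represents the functional $p\mapsto p(0)e^{-Ng(0)}$. Applying \eqref{submean} to $p_0-u$ gives $\mathbf R_N(0)=p_0(0)e^{-Ng(0)}=NB(0)+O(N^{1/2-M})$.
\end{proof}

\begin{lem}\label{Lem_bulkvar}
Let $f$ be smooth and supported in a fixed compact subset of the interior of $S$, with $\Delta(Q+f)>0$. Then $(Q+f,\tau)$ is regular with droplet $S$, and
\[
\EE_N(Q+f,\tau)-\EE_N(Q,\tau)\sim\sum_{k\ge1}b_k(\q,f)N^{-k}.
\]
\end{lem}

\begin{proof}
The equilibrium measure of $Q+sf$ is $\mu+s\Delta f\,dA$. Along this family, $\dot\varphi=\Delta f/(2\rho)$, and therefore
\[
\dot I=\int f\rho\,dA,\qquad\dot P=\int f\Delta\varphi\,dA,\qquad\dot F=\frac16\int\nabla\varphi\cdot\nabla\dot\varphi\,dA=-\frac13\int f\Delta\Big(\frac{\Delta\varphi}\rho\Big)dA .
\]
By Lemma~\ref{Lem_bulk}, $\frac d{ds}\FF_N$ consists of the first three terms of $\frac d{ds}\log\ZZ_n=-N\int f\mathbf R_N\,dA$. Integrate over $s\in[0,1]$.
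\end{proof}

\subsection{Comparison of nearby potentials}
We abbreviate $\EE_N(Q):=\EE_N(Q,1)$.

\begin{lem}\label{Lem_local}
If $(Q_0,1)$ is regular, then on a neighborhood of $Q_0$ in $C^\infty(K)$,
\[
\EE_N(Q)-\EE_N(Q_0)\sim\sum_{k\ge1}b_k(Q)N^{-k}.
\]
\end{lem}

\begin{proof}
Let $\mathsf g_t$ denote growth for time $t$ into each of $\Omega_0,\dots,\Omega_d$ in turn. By Lemma~\ref{Lem_stability}, there is $\delta>0$ such that all pairs encountered are regular when $t\le2\delta$ and the initial pair is near $(Q_0,1)$. Since $v>0$, the droplets of $\mathsf g_t(Q_0,1)$ with $\delta\le t\le2\delta$ contain a fixed neighborhood of the droplet $S_0$ of $Q_0$.

Let $\vartheta$ be a cutoff supported in the interior of this neighborhood and equal to $1$ near $S_0$. Put $Q_1=Q_0+\vartheta(Q-Q_0)$. For $Q$ near $Q_0$, the potentials $Q$ and $Q_1$ coincide near their common droplet. So $\EE_N(Q)-\EE_N(Q_1)=O(e^{-cN})$ by \eqref{localization}. Now follow the chain
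\[
(Q_1,1)\longrightarrow\mathsf g_t(Q_1,1)\longrightarrow\mathsf g_t(Q_0,1)\longrightarrow(Q_0,1).
\]
Lemma~\ref{Lem_growth} applies to the outer arrows and Lemma~\ref{Lem_bulkvar} to the middle one. We obtain
\[
\EE_N(Q)-\EE_N(Q_0)\sim\sum_{k\ge1}b_k(Q,t)N^{-k},
\]
uniformly for $t\in[\delta,2\delta]\cap N^{-1}\Z$.

The left-hand side does not involve $t$. Comparing two rational values of $t$ along multiples of a common denominator, and then using continuity, we see that $b_k(Q,t)$ is independent of $t$. Thus the expansion holds for all large $N$.
\end{proof}

\subsection{A reference model}
Fix distinct points $a_1,\dots,a_d\in\D$. For small $c>0$, put
\[
Q^c(z):=|z|^2-c\sum_{\ell=1}^d\log|z-a_\ell|^2 .
\]
This potential is regular. Its droplet is the disc $|z|^2\le1+cd$ with the discs $|z-a_\ell|^2<c$ removed.

\begin{lem}\label{Lem_reference}
For small $c_0>0$, we have $\EE_N(Q^{c_0})\sim\sum_{k\ge1}c_kN^{-k}$.
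\end{lem}

\begin{proof}
Take $c=k/N$ near $c_0$, with $k$ an integer, and put $n=N+kd$. We work in $L^2(\C,e^{-N|z|^2}dA)$. There $\ZZ_N$ is the Gram determinant of $z^j\prod_\ell(z-a_\ell)^k$, $j<N$. The Gram determinant of $1,\dots,z^{n-1}$ is $g_n:=\prod_{j<n}j!/N^{j+1}$. Let $\Pi$ be the projection onto $\PP_n$, and put
\[
e_{\ell j}(z):=(N^{j+1}/j!)^{1/2}(z-a_\ell)^je^{N\bar a_\ell z-N|a_\ell|^2/2},\qquad0\le j<k .
\]
For each $\ell$ these functions are orthonormal. For a polynomial $p$,
\[
\langle p,e_{\ell j}\rangle=(j!/N^{j+1})^{1/2}e^{-N|a_\ell|^2/2}\,\frac{p^{(j)}(a_\ell)}{j!}+(\text{lower derivatives at }a_\ell).
\]
Hence the $\Pi e_{\ell j}$ span the orthogonal complement in $\PP_n$ of the multiples of $\prod_\ell(z-a_\ell)^k$. It follows that
\[
\ZZ_N=g_n\,\frac{\det\operatorname{Gram}(\Pi e_{\ell j})}{|\det(\langle z^i,e_{\ell j}\rangle)_{i<kd}|^2}.
\]

Fix a small $\epsilon>0$. By tail bounds for the gamma distribution, $e_{\ell j}$ has exponentially small mass outside $|z-a_\ell|<\sqrt c+\epsilon$. Likewise, a unit vector spanned by the $z^i$ with $i\ge n$ has exponentially small mass in $|z|<\sqrt{1+cd}-\epsilon$. So the numerator is $1+O(e^{-c'N})$. The denominator is a confluent Vandermonde determinant, and we get
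\[
\ZZ_N=g_n\,g_k^{-d}\,e^{Nk\sum|a_\ell|^2}\prod_{\ell<\ell'}|a_\ell-a_{\ell'}|^{-2k^2}\,\big(1+O(e^{-c'N})\big).
\]
Put $\iota(t)=\frac34t^2-\frac12t^2\log t$. The expansion of the Barnes $G$-function gives
\[
\log g_{Nt}=-N^2\iota(t)+\frac{Nt}2\log\frac{2\pi}N-\frac{\log(Nt)}{12}+\zeta'(-1)+\text{(a series in $(Nt)^{-2}$ with no constant term)}.
\]
Write $\mu$ as the area measure of the large disc minus those of the small discs. Then
\[
I=\iota(1+cd)-d\,\iota(c)-c\sum_\ell|a_\ell|^2+2c^2\sum_{\ell<\ell'}\log|a_\ell-a_{\ell'}|.
\]
Also $\varphi=0$, and Lemma~\ref{Lem_PA} gives $F=\frac d{12}\log c-\frac1{12}\log(1+cd)$. Therefore $\EE_N(Q^c)\sim\sum_{j\ge1}b_j(c)N^{-j}$, uniformly for $c\in N^{-1}\Z$ near $c_0$.

By Lemma~\ref{Lem_local}, $\EE_N(Q^{c_0})$ has an expansion of the same form. As at the end of that proof, its coefficients cannot depend on $c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_uniform}]
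Since $\oint\kappa\,ds=2\pi\chi$, we have $\EE_N(Q,\tau)=\EE_{N\tau}(Q/\tau,1)$. So we may take $\tau=1$. By Lemma~\ref{Lem_local}, it suffices to prove the expansion for each single $Q$.

Choose a smooth isotopy $S_s$, $0\le s\le1$, from $S$ to the droplet of $Q^{c_0}$ with the same number of holes. Choose probability measures $\mu_s=\rho_s\mathbf 1_{S_s}dA$, with smooth positive densities depending smoothly on $s$, that join the two equilibrium measures. The restriction of $L_{\mu_s}$ to $S_s$ is smooth up to the boundary, with bounds uniform in $s$. Transporting one extension operator along the isotopy, we extend these restrictions to a continuous path $Q_s$ in $C^\infty$.

By \eqref{quadratic}, each $Q_s$ is regular, with droplet $S_s$, on a neighborhood of $S_s$ of uniform width. On their droplets, the endpoints of the path agree with $Q$ and $Q^{c_0}$ up to constants. So they are joined to $Q$ and $Q^{c_0}$ by line segments with the same property.

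By Lemma~\ref{Lem_local} and \eqref{localization}, the validity of an expansion $\EE_N\sim\sum_{k\ge1}c_kN^{-k}$ is a locally constant property along this path. It holds at one end by Lemma~\ref{Lem_reference}, and hence at the other.
\end{proof}

\section{Proofs of Theorems~\ref{Thm_multi} and \ref{Thm_symplectic}}\label{Sec_multi}

\subsection{Interacting droplets}
Let $\q_i=(Q_i,\tau_i)$, $1\le i\le m$, be regular pairs on sets $K_i$, with droplets $S_i$, measures $\mu_i$ and constants $\gamma_i=0$. Suppose that the $K_i$ have disjoint, smoothly bounded compact neighborhoods $K_i'$ contained in $|z|<1/2$. Write $S$, $K$, $K'$ for the unions, and $\mu=\sum\mu_i$.

Let $\HH$ be the Hilbert space of real distributions $X=\sum X_i$ of finite energy, with $X_i$ supported in $K_i'$, under the inner product
\[
\langle X,Y\rangle:=\sum_iI_0(X_i,Y_i).
\]
Its norm is equivalent to that of $H^{-1}$. Let $\m(X)\in\R^m$ be the vector of the masses of the $X_i$. Let $\HH_S$ be the subspace of elements supported in $S$, and let $P_0$ be the projection onto $\HH_0:=\HH_S\cap\ker\m$.

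Let $k(z,w)$ be a real symmetric kernel, smooth and harmonic in each variable near $K'\times K'$. Define $T$ by $\langle X,TY\rangle=\iint k\,dX\,dY$, and put $T_0:=P_0TP_0$. Since $k$ is smooth, $T$ is of trace class. We assume that
\begin{equation}\label{T<1}
\langle X,TX\rangle<\|X\|^2\qquad(X\ne0).
\end{equation}
Fix $f\in C^\infty(K)$, and suppose that $n=N\sum\tau_i$ is an integer. With $X=\sum_j\delta_{z_j}-N\mu$, define
\[
\mathcal Y_N:=\frac1{n!}\int_{K^n}e^{\iint k\,dXdX+X(f)}\prod_{i=1}^m\Big(\prod_{\substack{j>l\\z_j,z_l\in K_i}}|z_j-z_l|^2\prod_{z_j\in K_i}e^{-NQ_i(z_j)}\Big)\prod_jdA(z_j).
\]
Put $\mathcal X_N:=\{x\in\R^m:\ N\tau_i+x_i\in\Z,\ \sum x_i=0\}$.

\begin{prop}\label{Prop_decoupling}
The quantity $\mathcal Y_N\exp(-\sum_i\FF_N(\q_i))$ has an expansion $\sum_{j\ge0}a_jN^{-j}$ to all orders. The $a_j$ are continuous functions of $(N\tau_i)_{i<m}$ modulo $\Z^{m-1}$, and
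\[
a_0=\frac{e^{C_0}}{\sqrt{\det(1-T_0)}}\sum_{x\in\mathcal X_N}\exp\max_{\substack{X\in\HH_S\\\m(X)=x}}\big(X(f-\varphi)-\langle X,(1-T)X\rangle\big),
\]
where $C_0:=\frac12\int_S\Delta f\,dA-\frac12\sum_i\Dir_{S_i}(\varphi)$.
\end{prop}

We shall use the following identity. If $X$ is supported in $S$ and has total mass zero, then $X(g)=\Dir_S(-L_X,g)$ and $I_0(X,X)=\frac12\Dir_S(L_X)$. Therefore
\begin{equation}\label{square}
X(g)-I_0(X,X)=\tfrac12\Dir_S(g)-\tfrac12\Dir_S(L_X+g).
\end{equation}

\begin{proof}
\emph{Step 1: Gaussian linearization.} Let $\HH_\partial\subset\HH$ consist of the elements supported on $\partial K'$. It contains the range of $T$, because $k$ is harmonic. For $\xi\in\HH_\partial$, put $f_\xi:=-L_{\xi_i}$ on $K_i'$. This function is harmonic in the interior of $K'$, and
\[
Y(f_\xi)=2\langle Y,\xi\rangle,\qquad\|f_\xi\|_{C^s(K)}\le C_s\|\xi\| .
\]
Let $X^\circ\in\HH$ be obtained from $X$ by spreading each point charge uniformly over a circle of radius $1/N$. By harmonicity, $\iint k\,dXdX=\langle X^\circ,TX^\circ\rangle$ and $X(f_\xi)=2\langle X^\circ,\xi\rangle$.

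Write $T=T_+-T_-$ for the spectral decomposition, and let $\xi_\pm\in\HH_\partial$ be independent centered Gaussian vectors with covariances $T_\pm/2$. Then
\[
e^{\iint k\,dXdX}=\mathbb E\,e^{X(f_{\xi_+})+iX(f_{\xi_-})}.
\]
Hence $\mathcal Y_Ne^{-\sum\FF_N(\q_i)}=\mathbb E\,y_N(\xi_++i\xi_-)$, where $y_N(\xi):=\sum_{x\in\mathcal X_N}y_N(\xi,x)$ and
\[
y_N(\xi,x):=\prod_ie^{-\FF_N(\q_i)-N\mu_i(f+f_\xi)}\,\ZZ_{N\tau_i+x_i}(NQ_i-f-f_\xi;K_i).
\]
Terms with a negative number of particles are zero.

\emph{Step 2: real $\xi$.} Put $\varrho:=1+\|\xi\|+|x|$, and suppose first that $\varrho\le N^{3/5}$. For $0\le s\le1/N$ and large $N$, the pairs
\[
\big(Q_i-s(f+f_\xi),\ \tau_i+sx_i\big)
\]
lie in a fixed compact set of regular pairs. Apply Proposition~\ref{Prop_uniform} at $s=1/N$ and expand in $s$. This gives
\begin{equation}\label{Taylor}
\log y_N(\xi,x)=\Xi(\xi,x)+\sum_{j=1}^{M-1}\pi_j(\xi,x)N^{-j}+O(\varrho^{M+2}N^{-M}),
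\end{equation}
where $\pi_j$ is a continuous polynomial of degree at most $j+2$.

To compute $\Xi$, let $\nu\in\HH_S$ be the $s$-derivative of $\mu$ at $s=0$. It satisfies $\m(\nu)=x$, and $\dot\gamma_i=-f-f_\xi-L_{\nu_i}$ on $S_i$. From $\dot I_i=\gamma_ix_i-\mu_i(f+f_\xi)$ we get
\[
-\tfrac12\sum\ddot I_i=\nu(f+f_\xi)-\|\nu\|^2,\qquad-\sum\dot P_i=-\nu(\varphi)+\tfrac12\int_S\Delta f\,dA .
\]
The quantity $\Xi$ is the sum of these two expressions. The relation for $\dot\gamma_i$ says that $\nu$ maximizes $X(f+f_\xi)-\|X\|^2$ on $\HH_S\cap\{\m=x\}$. Completing the square, and using \eqref{square} on each $S_i$, we find
\begin{equation}\label{Xi}
\Xi(\xi,x)=C_0+\max_{X\in\HH_S,\ \m(X)=x}\big(X(f-\varphi)+2\langle X,\xi\rangle-\|X\|^2\big).
\end{equation}
This is a quadratic polynomial, and its quadratic part in $\xi$ is $\|P_0\xi\|^2$.

Since $\m$ is bounded, there is $c>0$ such that every $X\in\HH$ with $\m(X)=x$ satisfies
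\[
2\langle X,\xi\rangle-\|X\|^2\le\Xi^*:=\|\xi\|^2-c\,|x-\m(\xi)|^2 .
\]
In particular, $\Xi\le\Xi^*+C\varrho$.

For arbitrary $(\xi,x)$ we use a crude bound. Spreading the charges does not increase the energy of a pair, and each charge acquires self-energy $\log N$. Moreover, $Q_i\ge L_{\mu_i}$, the function $L_{\mu_i}$ is Lipschitz, and $I_i=-I_0(\mu_i,\mu_i)$. So the integrand of $y_N(\xi,x)$ is at most $\exp(2\langle X^\circ,\xi\rangle-\|X^\circ\|^2+CN\log N)$. Therefore
\begin{equation}\label{crude}
y_N(\xi,x)\le\exp(\Xi^*+CN\log N).
\end{equation}

Exponentiate \eqref{Taylor} when $\varrho\le N^{3/5}$, in which case $\varrho^3/N=o(\varrho^2)$. Use \eqref{crude} when $\varrho>N^{3/5}$, in which case $N\log N=o(\varrho^2)$. For every $\epsilon>0$ and all $(\xi,x)$, we obtain
\[
\Big|y_N(\xi,x)-e^{\Xi}\sum_{j<M}p_j(\xi,x)N^{-j}\Big|\le C_{M,\epsilon}N^{-M}e^{\Xi^*+\epsilon\varrho^2},
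\]
where $p_0=1$ and $p_j$ is a continuous polynomial of degree at most $3j$. Put
\[
A_j(\xi):=\sum_{x\in\mathcal X_N}e^{\Xi}p_j,\qquad r_M:=y_N-\sum_{j<M}A_jN^{-j}.
\]
Summing over $x$ and renaming $\epsilon$, we get
\begin{equation}\label{real}
|r_M(\xi)|\le C_{M,\epsilon}N^{-M}e^{(1+\epsilon)\|\xi\|^2}\qquad(\xi\text{ real}).
\end{equation}

\emph{Step 3: complex $\xi$.} For real $\xi,\xi'$, we have $|y_N(\xi+i\xi')|\le y_N(\xi)$ and $\re\Xi(\xi+i\xi',x)\le\Xi(\xi,x)$. Hence
\begin{equation}\label{complex}
|r_M(\xi+i\xi')|+\sum_{j<M}|A_j(\xi+i\xi')|\le C_{M,\epsilon}(1+\|\xi'\|)^{3M}e^{(1+\epsilon)\|\xi\|^2}.
\end{equation}
By \eqref{T<1} and compactness, $\|T_+\|<1$. Fix $\epsilon,\delta>0$ with $(1+\epsilon)\|T_+\|<1$ and $(1+\epsilon)\delta^2\|T_-\|<1$.

Apply the two-constants theorem to $s\mapsto r_M(\xi_++s\xi_-)$ on the rectangle $|\re s|<\delta$, $0<\im s<2$. Use \eqref{real} on the bottom side and \eqref{complex} on the other sides. Let $\omega>0$ be the harmonic measure of the bottom side seen from $s=i$. Since $\xi_+\perp\xi_-$,
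\[
|r_M(\xi_++i\xi_-)|\le C_MN^{-\omega M}(1+\|\xi_-\|)^{3M}e^{(1+\epsilon)(\|\xi_+\|^2+\delta^2\|\xi_-\|^2)}.
\]
The right-hand side is integrable, because $\mathbb Ee^{a\|\xi_\pm\|^2}=\det(1-aT_\pm)^{-1/2}$ when $a\|T_\pm\|<1$. As $M$ is arbitrary and $\omega$ does not depend on $M$, the expansion follows with $a_j=\mathbb EA_j(\xi_++i\xi_-)$. These coefficients depend on $N$ only through $\mathcal X_N$. They are continuous by dominated convergence.

\emph{Step 4: the leading coefficient.} Suppose first that $\HH_0$ has finite dimension $l$. The exponential of the maximum in \eqref{Xi} is then $\pi^{-l/2}$ times the integral of the exponential over the affine space $\{\m=x\}$. Taking the expectation replaces $2\langle X,\xi\rangle$ by $\langle X,TX\rangle$. The remaining Gaussian integral gives the stated formula for $a_0$. In general, replace $P_0$ by finite rank projections increasing to it. The limit is justified by \eqref{complex} and by the fact that $T$ is of trace class.
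\end{proof}

\subsection{Random normal matrix ensemble}
Here we take $k(z,w)=\log|z-w|$ if $z$ and $w$ lie in different sets $K_i'$, and $k=0$ otherwise. Then $\langle X,(1-T)X\rangle=I_0(X,X)$, so \eqref{T<1} holds. The operator $T_0$ involves only neutral charges. It is therefore defined for droplets of any size, and is invariant under dilations.

\begin{lem}\label{Lem_gluing}
We have
\[
\GG(S)=\sum_{i=1}^m\GG(S_i)-\frac12\log\det(1-T_0)+\frac12\log\det(2\pi\Sigma).
\]
\end{lem}

\begin{proof}
Let $\Gamma=\partial S$ and $\Gamma_i=\partial S_i$. Let $\NN$ be the sum of the interior and exterior Dirichlet-to-Neumann operators on $\Gamma$, and let $\NN_i$ be the corresponding operator for $S_i$ alone. The gluing formula of Burghelea, Friedlander and Kappeler \cite{BFK} states that
\[
b(S):=\frac{\Det'\hat\C}{\operatorname{Area}(\hat\C)\,\Det S\,\Det(\hat\C\setminus S)}=C_\Gamma\frac{\det'\NN}{|\Gamma|}.
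\]
Here primes indicate that the zero mode is omitted, and $\log C_\Gamma$ is the integral over $\Gamma$ of a local density. In particular, $C_\Gamma=\prod C_{\Gamma_i}$.

By the Polyakov--Alvarez formula, $b(\overline\D)$ is conformally invariant. On the round sphere, the eigenvalue $l(l+1)$ has multiplicity $2l+1$, and on each hemisphere it has multiplicity $l$. The regularized product $\prod_{l\ge1}l(l+1)$ equals $2\pi$, so $b(\overline\D)=2\pi/4\pi=1/2$. Thus \eqref{G def} becomes
\[
2\GG(S)=\log\big(2b(S)\Det S\big)-\chi\log\Det\D .
\]
It therefore suffices to prove that
\begin{equation}\label{DN}
\frac{\det'\NN}{|\Gamma|}=\frac{\det(4\pi\Sigma)}{\det(1-T_0)}\prod_i\frac{\det'\NN_i}{|\Gamma_i|}.
\end{equation}

Split the mean-zero functions in $L^2(\Gamma)$ as $L_0\oplus L_1$. Here $L_0$ consists of the functions with mean zero on every $\Gamma_i$, and $L_1$ of those that are constant on every $\Gamma_i$. The inverse of $\NN$ on $L_0\oplus L_1$ is the compression $A$ of the operator with kernel $-\frac1{2\pi}\log|z-w|$. Let $A_0$ be the inverse of $\bigoplus\NN_i$ on $L_0$. Then $A-(A_0\oplus1)$ is smoothing.

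Under smoothing perturbations, the ratio of regularized determinants is a Fredholm determinant \cite{KV}. Taking a Schur complement, we get
\[
\frac{\prod_i\det'\NN_i}{\det'\NN}=\det\big((A_0\oplus1)^{-1}A\big)=\frac{\det(A_0^{-1}A|_{L_0})}{\det(\NN|_{L_1})},
\]
where the restrictions denote compressions. Since $k$ is harmonic, the range of $T_0$ consists of charges on $\Gamma$. So the numerator is $\det(1-T_0)$.

The projections of $\mathbf 1_{\Gamma_1},\dots,\mathbf 1_{\Gamma_{m-1}}$ onto $L_1$ form a basis with Gram determinant $\prod_{i\le m}|\Gamma_i|/|\Gamma|$. In this basis the quadratic form of $\NN$ has matrix $4\pi\Sigma$. This proves \eqref{DN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_multi}]
By Lemmas~\ref{Lem_PA} and \ref{Lem_gluing}, $\GG(aS)=\GG(S)-\frac\chi6\log a$. Hence $F_Q[S]$ is invariant under dilations, and replacing $Q$ by $Q(\cdot/a)$ adds $N(N+1)\log a$ to both sides of the expansion. So we may assume that $S\subset\{|z|<1/2\}$. Adding a constant to $Q$, we may also assume that $\gamma=0$.

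Let $\mu_i=\mu_Q|_{S_i}$ and $Q_i=Q-\sum_{j\ne i}L_{\mu_j}$. Each pair $(Q_i,\mu_Q(S_i))$ is regular on a thin neighborhood $K_i$ of $S_i$, with $\gamma_i=0$. Expand the interaction between different components around $N\mu_Q$ and use \eqref{localization}. With $f=0$, this gives
\[
\ZZ_N=\exp\Big(N^2\sum_{i\ne j}I_0(\mu_i,\mu_j)\Big)\,\mathcal Y_N\,\big(1+O(e^{-cN})\big).
\]
Since $I_i=-I_0(\mu_i,\mu_i)$ and $I_Q[\mu_Q]=-I_0(\mu_Q,\mu_Q)$, the terms of order $N^2$ add up to $-N^2I_Q[\mu_Q]$. The entropy, the Euler characteristic and the last three terms of \eqref{F def} are additive over components.

It remains to evaluate $a_0$. The constraint $\m(X)=x$ reads $\Dir_S(L_X-\varphi,\mathbf 1_{S_i})=\alpha_i-x_i$ for $i<m$. By \eqref{square} with $g=-\varphi$, the maximum in $a_0$ equals
\[
\tfrac12\Dir_S(\varphi)-\tfrac12(x-\alpha)\cdot\Sigma^{-1}(x-\alpha),\qquad x=(x_i)_{i<m}.
\]
Poisson summation gives
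\[
\sum_{x\in\Z^{m-1}-N\boldsymbol\tau}e^{-\frac12(x-\alpha)\cdot\Sigma^{-1}(x-\alpha)}=\sqrt{\det(2\pi\Sigma)}\;\Theta(N\boldsymbol\tau+\alpha).
\]
By Lemma~\ref{Lem_gluing}, we conclude that
\[
\sum_iF_Q[S_i]+\log a_0=F_Q[S]+\log\Theta(N\boldsymbol\tau+\alpha).
\]
Since $a_0$ is bounded away from zero, we may take the logarithm of the expansion in Proposition~\ref{Prop_decoupling}.
\end{proof}

\subsection{Planar symplectic ensemble}

\begin{proof}[Proof of Theorem~\ref{Thm_symplectic}]
A dilation adds $2N(N+1)\log a$ to both sides. So we may again assume that $S\subset\{|z|<1/2\}$ and $\gamma=0$.

As a function of one particle, the integrand is $|z-\bar z|^2|p(z)|^2e^{-2NQ(z)}$ with $\deg p=2N-2$. We have $|z-\bar z|\le2|z|$ everywhere, and $|z|\le C|z-\bar z|$ near $S$. Applying \eqref{localization} to $zp$, with $2N$ in place of $N$, confines all particles to a thin neighborhood of $S$. By symmetry, we may place them all near $S^+$ at the cost of a factor $2^N$.

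Let $\mu^\pm$ be the restrictions of $\mu_Q$ to the two half-planes. We apply Proposition~\ref{Prop_decoupling} with $2N$ in place of $N$, and with
\[
m=1,\qquad\q_1=(Q-L_{\mu^-},\tfrac12),\qquad k(z,w)=\log|z-\bar w|,\qquad f=\log|z-\bar z| .
\]
If $X^*$ is the mirror image of $X$, then $\langle X,(1-T)X\rangle=\frac12I_0(X+X^*,X+X^*)$. So \eqref{T<1} holds. The identity
\[
\prod_{j>l}|z_j-\bar z_l|^2\prod_j|z_j-\bar z_j|^2=\prod_{j,l}|z_j-\bar z_l|\prod_je^{f(z_j)}
\]
gives
\[
\wt\ZZ_N=2^N\exp\big(4N^2I_0(\mu^+,\mu^-)+2N\mu^+(f)\big)\,\mathcal Y_{2N}\,\big(1+O(e^{-cN})\big).
\]
Only $x=0$ occurs in $a_0$. The maximizer of \eqref{square} for $g=f-\varphi$ is symmetric under conjugation, so the maximum in $a_0$ is $\frac14\Dir_S(f-\varphi)$. Adding $\FF_{2N}(\q_1)$ and using $\chi(S^+)=\chi/2$ completes the proof.
\end{proof}

\section{Examples}\label{Sec_examples}

\subsection{Radially symmetric potentials}
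If $S=\{r_0\le|z|\le r_1\}$, then $\varphi^S$ is locally constant outside $S$, and $\GG(S)=\frac16\log(r_0/r_1)$. Therefore
\[
F_Q[S]=\frac1{12}\log\frac{r_0^2\rho(r_0)}{r_1^2\rho(r_1)}-\frac1{16}\,\frac{r\rho'}\rho\Big|_{r_0}^{r_1}+\frac1{24}\int_{r_0}^{r_1}\Big(\frac{\rho'}\rho\Big)^2r\,dr .
\]
For a disc, the contributions of the inner circle are absent. These are the constants of \cite{BKS}.

If $S$ has two components separated by a gap $b<|z|<a$, with $S_1$ the inner one, then
\[
\Sigma=\frac1{2\log(a/b)},\qquad\alpha=\Sigma\,(\varphi(a)-\varphi(b)),\qquad\det(1-T_0)=\prod_{k\ge1}\big(1-(b/a)^{2k}\big)^2 .
\]
In this case $\Theta$ is a Jacobi theta function, as in \cite{ACC}.

\subsection{Elliptic Ginibre ensemble}
Let $Q=(|z|^2-t\re z^2)/(1-t^2)$ with $0\le t<1$. Then $\psi_0=1/w+tw$, and Lemma~\ref{Lem_PA} gives $\GG(S)=-\frac1{12}\log(1-t^2)$. Since $\varphi=-\frac12\log(1-t^2)$, the curvature term in \eqref{F def} cancels this, and $F_Q[S]=0$. This agrees with the exact formula $\ZZ_N=(1-t^2)^{N/2}\prod_{j<N}j!/N^{j+1}$.

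\end{document}
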